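\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ptp}{\mathbin{\widehat{\otimes}_\pi}}

\begin{document}
\title[Separable Lotz spaces]{Separable Lotz Spaces: Characterization, Embeddings, and the Scalar-plus-Nuclear Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
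A Banach space has the Lotz property if all its $C_0$-semigroups are uniformly continuous. Ara\'ujo, Azevedo, Bezerra and Barbosa showed that a weakly compactly generated (WCG) Lotz space must be separable, and found hereditarily indecomposable examples. We characterize the WCG Lotz spaces, and we prove that every separable B-convex space, as well as $L_1[0,1]$, embeds isometrically into a separable Lotz space. We also construct an infinite-dimensional separable Lotz space with the Schur property and cotype~$2$ on which every operator is a scalar multiple of the identity plus a nuclear operator. The spaces come from a variant of Pisier's pushout construction, performed on two spaces at once so that a bilinear pairing between them is preserved. All three results hold over both scalar fields.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a Banach space over $\K=\mathbb R$ or $\mathbb C$, and let $\Lop(X)$ be its algebra of bounded operators. A \emph{$C_0$-semigroup} on $X$ is a strongly continuous map $T\colon[0,\infty)\to\Lop(X)$ with $T(0)=I$ and $T(s+t)=T(s)T(t)$. This map is norm continuous exactly when the generator of the semigroup is bounded. If that happens for all $C_0$-semigroups on $X$, then $X$ has the \emph{Lotz property}; otherwise $X$ is \emph{non-Lotz}. Grothendieck spaces with the Dunford--Pettis property are Lotz \cite{Lotz}, and Leung \cite{Leung} weakened the second hypothesis. At the other end, a non-Lotz space always has an infinite-dimensional separable quotient \cite{ABS}.

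Ara\'ujo, Azevedo, Bezerra and Barbosa \cite[Theorem~1.1]{AABB} studied the property in weakly compactly generated (WCG) spaces. They proved that nonseparable WCG spaces are non-Lotz and that infinite-dimensional separable Lotz spaces exist. Their examples are subspaces of spaces of Argyros and Motakis. They are hereditarily indecomposable, so none of them contains $\ell_2$, or any other $\ell_p$. This leads to the question
\begin{equation}\label{eq:question}
\text{Which WCG spaces are Lotz, and which subspaces can they have?}
\end{equation}
Recall that a space is \emph{B-convex} if it has nontrivial Rademacher type. All uniformly convex spaces are B-convex.

\begin{theorem}\label{thm:main}
The following hold over both scalar fields.
\begin{enumerate}[label=\textup{(\roman*)}]
\item A WCG space has the Lotz property if and only if it is separable and, for every equivalent norm, every sequence of contractions converging strongly to $I$ converges to $I$ in norm.
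\item Every separable B-convex space, and also $L_1[0,1]$, embeds isometrically into a separable Lotz space on which every operator is a scalar multiple of the identity plus a strictly singular operator.
\item There is an infinite-dimensional separable Lotz space with the Schur property and cotype $2$ on which every operator is a scalar multiple of the identity plus a nuclear operator.
\end{enumerate}
\end{theorem}

In particular, every $L_p[0,1]$ with $1\le p<\infty$ is a subspace of a separable Lotz space. Some hypothesis is needed in (ii), since no separable Lotz space contains $c_0$. Parts (ii) and (iii) both come from the next result. For $u=\sum_jx_j\otimes f_j\in X\ptp X^*$ and $T\in\Lop(X)$, write $u(T)=\sum_jf_j(Tx_j)$.

\begin{theorem}\label{thm:construction-intro}
There is an absolute constant $C$ with the following property. Every separable real Banach space $E$ is isometrically a subspace of a separable space $X$ such that $X/E$ is an infinite-dimensional Schur space and, for some $\beta\in X\ptp X^*$ with $\beta(I)=1$,
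\begin{equation}\label{eq:main}
\Big|\sum_{i=1}^kf_i\big((T-\beta(T)I)ae_i\big)\Big|\le C\|T\|.
\end{equation}
Here $T\in\Lop(X)$ and $k\geq1$ are arbitrary, $a\colon\ell_2^k\to X$ is any contraction, and $f_1,\dots,f_k\in X^*$ are any functionals with $\sum_i\|f_i\|^2\le1$ and $\sum_i|f_i(x)|\le\|x\|$ for $x\in E$.
\end{theorem}

For $E=\{0\}$, inequality \eqref{eq:main} says that $T-\beta(T)I$ is $2$-summing. The link with semigroups is that $\beta$ is continuous along strongly convergent sequences of operators. It vanishes on the resolvents of an unbounded generator $A$, whereas $\lambda R(\lambda,A)\to I$ strongly.

The closest earlier construction is that of Pisier \cite{Pisier83,Pisier86}. He iterated Kislyakov's pushout \cite{Kislyakov} to obtain a space on which the injective and projective tensor norms are equivalent and every approximable operator is nuclear. Whether all compact operators on an infinite-dimensional space can be nuclear is an old question; see \cite{DJ,John,Pisier86}. Part (iii) answers it affirmatively, and we know of no earlier example. The first space on which every operator is scalar plus compact is due to Argyros and Haydon \cite{AH}. Every separable uniformly convex space embeds into a space of that kind \cite{AFH}, and every separable reflexive space embeds into an indecomposable one \cite{AR}. The spaces of \cite{AH,AFH} have Schauder bases and are therefore non-Lotz.

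We take from Pisier the preservation of a lifting property under small pushouts, and the use of Kashin decompositions to make a tensor small. The telescoping sum in Lemma~\ref{lem:two} is modelled on Blei's proof of Grothendieck's inequality \cite{Blei}. The Schur property of the limit is due to Bourgain and Pisier \cite{BP}, and the use of a trace-like functional against approximation goes back to Enflo \cite{Enflo}. The new step is to enlarge a space of vectors and a space of functionals together while keeping their pairing bounded. We show that this can be done so as to give small projective norm to any suitable Hilbertian tensor on which the pairing vanishes identically (Proposition~\ref{prop:isotropic}). Part (i) adapts the exponential device by which Casazza and Kalton \cite{CK} derived the commuting metric approximation property from the metric one.

Section~\ref{sec:WCG} proves part (i). Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:criterion} gives a criterion for the Lotz property. The space is constructed in Section~\ref{sec:construction} and its operators are studied in Section~\ref{sec:operators}. Section~\ref{sec:final} completes the proof of Theorem~\ref{thm:main} and lists what remains open.

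\section{WCG spaces and sequences of contractions}\label{sec:WCG}

\begin{theorem}\label{thm:characterization}
A separable Banach space $X$ is non-Lotz if and only if, for some equivalent norm, there are contractions $U_n\in\Lop(X)$ such that $U_n\to I$ strongly and $\inf_n\|U_n-I\|>0$.
\end{theorem}

\begin{proof}
Let $(T(t))$ be a $C_0$-semigroup that is not uniformly continuous. After multiplication by $e^{-\omega t}$ it is bounded, and it is then contractive for the norm $\sup_t\|T(t)x\|$. Take $U_n=T(t_n)$ for suitable $t_n\downarrow0$.

Conversely, fix $0<\delta<\inf_n\|U_n-I\|$, so that $\delta<2$, and a dense sequence $(x_j)$ in $X$. Starting from $A_0=0$, we choose times $t_N$, unit vectors $z_N$ and operators
\[
A_N=A_{N-1}+c_N(U_{n_N}-I),\qquad c_N>0.
\]
Each $A_N$ has the form $c(U-I)$ with $c\ge0$ and $\|U\|\le1$. Hence $\|e^{tA_N}\|\le1$ for $t\ge0$.

At step $N$, pick $0<t_N\le1/N$ with $t_N\|A_{N-1}\|\le\delta/16$, and put $c_N=1/(8t_N)$. Let $D_N=\{x_1,\dots,x_N,z_1,\dots,z_{N-1}\}$. The set $\{e^{sA_{N-1}}x:0\le s\le N,\ x\in D_N\}$ is compact, so $U_n\to I$ uniformly on it. By the formula
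\[
e^{tA_N}x-e^{tA_{N-1}}x=c_N\int_0^te^{(t-s)A_N}(U_{n_N}-I)e^{sA_{N-1}}x\,ds,
\]
a sufficiently large $n_N$ gives
\begin{equation}\label{eq:duhamel}
\|e^{tA_N}x-e^{tA_{N-1}}x\|\le2^{-N}\delta/64\qquad(0\le t\le N,\ x\in D_N).
\end{equation}
The operator $B=t_NA_N$ satisfies $\delta/16<\|B\|<1/2$. Therefore $\|e^B-I\|\ge\|B\|-\|B\|^2>\delta/32$, and we choose $z_N$ with $\|e^Bz_N-z_N\|>\delta/32$.

By \eqref{eq:duhamel} and density, $T(t)x=\lim_Ne^{tA_N}x$ exists for every $x$, uniformly for bounded $t$. The limit is a $C_0$-semigroup of contractions. Using \eqref{eq:duhamel} at all steps after the $N$th, we get $\|T(t_N)z_N-z_N\|\ge\delta/64$. Since $t_N\to0$, the semigroup is not uniformly continuous.
\end{proof}

\begin{corollary}\label{cor:MCAP}
An infinite-dimensional separable space that has the metric compact approximation property in some equivalent norm is non-Lotz.
\end{corollary}

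\begin{proof}
By separability there are compact contractions $U_n\to I$ strongly, and compactness forces $\|U_n-I\|\ge1$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}, \ref{sec:construction} and \ref{sec:operators} the scalars are real.

\subsection{Tensors and Euclidean subspaces}

The letter $H$ denotes a finite-dimensional Euclidean space, with an orthonormal basis $(e_i)$. For operators $a\colon H\to V$ and $b\colon H\to W$, put
\[
[a,b]=\sum_iae_i\otimes be_i\in V\otimes W.
\]
This tensor does not depend on the basis. We write $\pi$ for the projective norm. We shall use that $2$-summing operators are strictly singular and factor through Hilbert spaces \cite{DJT}.

Every probability space $\Omega$ below is finite, with no points of measure zero, and $\ip{\varphi}{\psi}=\Ex\varphi\psi$. A subspace $R\subset L_1(\Omega)$ is \emph{$K$-Euclidean} if $\|\varphi\|_2\le K\|\varphi\|_1$ for $\varphi\in R$. We need two known theorems.

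\begin{theorem}[Kashin, Szarek]\label{thm:kashin}
There is $K$ such that, for each $n$, the space $L_2$ on $3n$ equally likely points is the orthogonal sum of three $n$-dimensional subspaces, the sum of any two of which is $K$-Euclidean.
\end{theorem}

A random orthogonal decomposition has this property; see \cite{Kashin,Szarek} and \cite[Chapter~7]{Pisier86}. We fix such a constant $K\ge4$.

\begin{theorem}[Figiel--Tomczak-Jaegermann \cite{FTJ}, Pisier \cite{Pisier82}]\label{thm:FTJ}
If $E$ is B-convex, there is $c_E\ge1$ such that, for every infinite-dimensional closed subspace $E_0\subset E$ and every $k$, there are $a\colon\ell_2^k\to E_0$ and $Q\colon E\to\ell_2^k$ with $Qa=I$, $\|a\|\le1$ and $\|Q\|\le c_E$.
\end{theorem}

\subsection{Rademacher liftings}

Let $\Delta_H=\{-1,1\}^{\dim H}$ with the uniform probability. Define the isometry $r\colon H\to L_2(\Delta_H)$ by $(rh)(\varepsilon)=\sum_ih_i\varepsilon_i$. Then
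\[
\|rh\|_4\le3^{1/4}\|h\|,\qquad\|rh\|_\infty=\sum_i|h_i|,
\]
and $rH$ is $K$-Euclidean. A \emph{lifting} of $Q\colon V\to H$ is an operator $g\colon V\to L_\infty(\Delta_H)$ with $r^*g=Q$. The next lemma is a form of a theorem of Kislyakov \cite{Kislyakov} and Pisier \cite{Pisier78}.

\begin{lemma}\label{lem:L1}
There is $\kappa_0\ge1$ such that every $Q\colon L_1(\Omega)\to H$ vanishing on a $K$-Euclidean subspace $R$ has a lifting that vanishes on $R$ and has norm at most $\kappa_0\|Q\|$.
\end{lemma}

\begin{proof}
Assume $\|Q\|\le1$, and write $Q\varphi=\Ex_\omega\varphi(\omega)q(\omega)$ with $\|q(\omega)\|\le1$. Put $g_0(\omega,\varepsilon)=\ip{q(\omega)}{\varepsilon}$. Then $g_0(\cdot,\varepsilon)\perp R$ and $\Ex_\varepsilon g_0^4\le3$. For $s>0$, let
\[
e=g_0\mathbf 1_{\{|g_0|>s\}},\qquad m(\varepsilon)=\|e(\cdot,\varepsilon)\|_2,\qquad B=\{m>1\}.
\]
For each $\omega$ we have $\Ex_\varepsilon e^2\le3/s^2$. Hence $\mathbb P(B)\le\Ex m^2\le3/s^2$.

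The functional $e(\cdot,\varepsilon)$ has norm at most $Km(\varepsilon)$ on $R\subset L_1$. By Hahn--Banach there is $c(\cdot,\varepsilon)$, bounded by $Km(\varepsilon)$, with $(e-c)(\cdot,\varepsilon)\perp R$. Set $g_1=(g_0-e+c)\mathbf 1_{\{\varepsilon\notin B\}}$. Then $|g_1|\le s+K$ and $g_1(\cdot,\varepsilon)\perp R$. For every $\omega$,
\[
\|(g_0-g_1)(\omega,\cdot)\|_2\le\frac{\sqrt3\,(1+K)}{s}+\Big(\frac3s\Big)^{1/2}\le\frac12,
\]
once $s$ is large in terms of $K$. So the kernel $g_1$ defines an operator of norm at most $s+K$ that vanishes on $R$ and satisfies $\|Q-r^*g_1\|\le1/2$. Repeat the argument with $Q-r^*g_1$ and sum the resulting series. This gives $\kappa_0=2(s+K)$.
\end{proof}

\subsection{Elementary extensions}

From now on,
\[
\kappa=2\kappa_0,\qquad\eta=\frac1{2(1+\kappa_0)}.
\]

\begin{definition}
Let $R\subset L_1(\Omega)$ be $K$-Euclidean, and let $\rho\colon R\to V$ have norm at most $\eta$ for the $L_1$-norm. The space
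\[
V'=\big(V\oplus_1L_1(\Omega)\big)\big/\{(-\rho\varphi,\varphi):\varphi\in R\}
\]
is an \emph{elementary extension} of $V$. A space is \emph{built over $E$} if it is obtained from $E$ by finitely many elementary extensions, possibly none.
\end{definition}

Since $\|\rho\|\le1$, the space $V$ embeds isometrically in $V'$. The canonical contraction $y\colon L_1(\Omega)\to V'$ extends $\rho$. Operators on $V'$ correspond to pairs of operators on $V$ and $L_1(\Omega)$ that respect this relation, and the norm is the larger of the two norms. Taking $R=\{0\}$ shows that $V\oplus_1\ell_1^N$ is an elementary extension of $V$. Composing each $\rho$ with a quotient map gives the following fact:
\begin{equation}\label{eq:quotient}
\text{if $V'$ is built over $V$ and $F\subset V$ is a closed subspace, then $V'/F$ is built over $V/F$.}
\end{equation}

\begin{lemma}\label{lem:lift}
Let $V$ be built over $E$, or be the completed union of an infinite chain of elementary extensions starting at $E$. Let $Q\colon V\to H$ satisfy $\|Q\|\le m$ and $\|rQx\|_\infty\le m\|x\|$ for $x\in E$.
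\begin{enumerate}[label=\textup{(\roman*)}]
\item $Q$ has a lifting of norm at most $\kappa m$ that equals $rQ$ on $E$.
\item For $0<\delta<1$, $Q$ has a lifting $g=rQ+N$ with $\|g\|\le\kappa^{3/2}\delta^{-1/2}m$, where $N$ vanishes on $E$, has norm at most $\delta m$ as an operator into $L_2(\Delta_H)$, and takes values orthogonal to the constants and to $rH$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Start with $rQ$ on $E$. Suppose that a lifting $g$ of norm at most $\kappa m$ is given on one space of the chain, and let $R,\rho,y$ describe the next extension. Extend $g\rho$ coordinatewise to $g_1\colon L_1(\Omega)\to L_\infty(\Delta_H)$ with $\|g_1\|\le\eta\kappa m$. The operator $Qy-r^*g_1$ vanishes on $R$. Let $g_2$ be its lifting from Lemma~\ref{lem:L1}. Then $g_1+g_2$ lifts $Qy$, agrees with $g\rho$ on $R$, and has norm at most
\[
\eta\kappa m+\kappa_0(m+\eta\kappa m)=\kappa m.
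\]
So $g$ extends to the next space with the same bound.

(ii) Let $D_\tau$ multiply the Walsh functions of degree $j$ by $\tau^j$. For $|\tau|\le1$ it is an average of translations, hence a contraction on $L_\infty(\Delta_H)$. Take $\tau=(\delta/\kappa)^{1/2}$ and compose the lifting from (i) with $(D_\tau-D_{-\tau})/(2\tau)$. This operator has norm at most $1/\tau$ on $L_\infty$. It fixes degree one, annihilates the even degrees, and multiplies the other degrees by at most $\tau^2$.
\end{proof}

\begin{lemma}[Bourgain--Pisier \cite{BP}]\label{lem:schur}
The completed union $Y$ of a chain $\{0\}=Y_0\subset Y_1\subset\cdots$ of elementary extensions has the Schur property.
\end{lemma}

\begin{proof}
Suppose that $(z_j)$ is normalized and weakly null, and let $x\in Y_m$. Take a norming functional $f$ for $x$ on $Y_m$. Extend it step by step, so that it has norm at most $\eta\le1/2$ on every later summand $L_1(\Omega)$. Since $Y_m$ is finite-dimensional, $\dist(z_j,Y_m)\ge1/3$ for large $j$. Choose $f_j\in Y_m^\perp$ of norm $1/2$ with $f_j(z_j)\ge1/6$. The functionals $f\pm f_j$ have norm at most one on $Y_m$ and on each later summand, hence on $Y$. It follows that
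\[
\liminf_j\|x+\lambda z_j\|\ge\|x\|+|\lambda|/6\qquad(\lambda\in\mathbb R).
\]
By density this holds for all $x\in Y$. The usual selection with finite nets now gives a subsequence of $(z_j)$ equivalent to the $\ell_1$ basis, which is impossible.
\end{proof}

\section{A trace criterion for the Lotz property}\label{sec:criterion}

The following is a variant of the resolvent argument in \cite{AABB}. A continuity assumption replaces the nilpotence assumption made there.

\begin{theorem}\label{thm:criterion}
Let $X$ be a real or complex Banach space, and let $\chi\colon\Lop(X)\to\K$ be linear. Suppose that $T-\chi(T)I$ is strictly singular for every $T$, and that $\chi(T_n)\to1$ whenever $T_n\to I$ strongly. Then $X$ has the Lotz property.
\end{theorem}

\begin{proof}
Let $A$ generate a $C_0$-semigroup. For large integers $n$ the resolvent $R(n,A)$ exists, and $nR(n,A)\to I$ strongly \cite[Chapter~II]{EN}. Hence $\chi(R(n,A))\ne0$ for some $n$. This resolvent is a nonzero multiple of $I$ plus a strictly singular operator, so it is Fredholm and has closed range. Its range is the dense domain of $A$. Thus $A$ is everywhere defined, and it is bounded by the closed graph theorem.
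\end{proof}

If $\beta\in X\ptp X^*$ and $\beta(I)=1$, then $\chi(T)=\beta(T)$ satisfies the continuity assumption, by uniform boundedness and dominated convergence.

\section{The construction of the space}\label{sec:construction}

Fix a separable real Banach space $E$.

\begin{definition}\label{def:tame}
Let $V\supset E$. An operator $Q\colon V\to\ell_2^k$ is \emph{tame} if at least one of the following holds:
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item $\sum_i|\ip{Qx}{e_i}|\le\|x\|$ for all $x\in E$;
\item $Q$ vanishes on a closed subspace $E'\subset E$ such that $E/E'$ is isometric to some $\ell_1^N$.
\end{enumerate}
\end{definition}

Tameness depends only on $Q|_E$, and it survives multiplication by a number in $[0,1]$. Condition (T2) is needed only for $E=L_1[0,1]$.

\subsection{Two orthogonal liftings}

The point of the next lemma is that the subspaces it produces are Euclidean with the original constant $K$, which does not deteriorate. They can therefore be used in further elementary extensions.

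\begin{lemma}\label{lem:two}
Let $V$ be built over $E$ and $W$ over $\{0\}$, and let $H=\ell_2^k$. Let $Q\colon V\to H$ and $Q'\colon W\to H$ be contractions, with $Q$ tame. There are a finite probability space $\Omega$, an isometric identification of $H$ with a subspace of $L_2(\Omega)$, subspaces $F_+,F_-\subset L_2(\Omega)$, and operators $G\colon V\to L_\infty(\Omega)$ and $G'\colon W\to L_\infty(\Omega)$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H,F_+,F_-$ are pairwise orthogonal, and $H\oplus F_+$ and $H\oplus F_-$ are $K$-Euclidean;
\item $Gv-Qv\in F_+$ for $v\in V$, and $G'w-Q'w\in F_-$ for $w\in W$;
\item $\|G\|,\|G'\|\le C_1:=1+3\kappa^{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under (T2), the space $V/E'$ is built over $\ell_1^N$ by \eqref{eq:quotient}, hence over $\{0\}$. We may then replace $V$ by $V/E'$ and $E$ by $\{0\}$. So assume (T1). Let $d=\dim(V/E)+\dim W$, and choose $n\ge1$ with $2^n\ge\sqrt d$.

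Put $H_0=H$, $Q_0=Q$ and $Q_0'=Q'$. We define Euclidean spaces $H_j$, with cubes $\Delta_j$ and Rademacher maps $r_j$, and operators $Q_j\colon V\to H_j$ and $Q_j'\colon W\to H_j$ of norm at most $2^{-j}$, where $Q_j|_E=0$ for $j\ge1$. For $0\le j<n$, Lemma~\ref{lem:lift}(ii) with $\delta=1/2$ and $m=2^{-j}$ gives liftings
\[
g_j=r_jQ_j+Q_{j+1},\qquad g_j'=r_jQ_j'+Q_{j+1}'
\]
of norm at most $\sqrt2\,\kappa^{3/2}2^{-j}$. Let $H_{j+1}\subset L_2(\Delta_j)$ be the span of the ranges of $Q_{j+1}$ and $Q_{j+1}'$. It is orthogonal to the constants and to $r_jH_j$, and its dimension is at most $d$. At the last step take $g_n=r_nQ_n$ and $g_n'=r_nQ_n'$. Their norms into $L_\infty(\Delta_n)$ are at most $\sqrt d\,2^{-n}\le1$.

Let $\Omega=\Delta_0\times\dots\times\Delta_n$, and identify $H$ with $r_0H_0$. The subspaces
\[
r_0H_0,\ H_1,\ r_1H_1,\ \dots,\ H_n,\ r_nH_n
\]
of $L_2(\Omega)$ are pairwise orthogonal. Define
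\[
F_\pm=\Big\{\sum_{j=1}^n(h_j\pm r_jh_j):h_j\in H_j\Big\},\qquad
G=\sum_{j=0}^ng_j,\qquad G'=\sum_{j=0}^n(-1)^jg_j'.
\]
Then (iii) holds. Since each $r_j$ is an isometry, $F_+\perp F_-$, and both are orthogonal to $H$. Property (ii) follows from
\[
G=r_0Q+\sum_{j=1}^n(Q_j+r_jQ_j),\qquad
G'=r_0Q'+\sum_{j=1}^n(-1)^{j-1}(Q_j'-r_jQ_j').
\]

Finally, let $\varphi=r_0h_0+\sum_{j\ge1}(h_j\pm r_jh_j)$, and put $\psi=r_0h_0\pm\sum_{j\ge1}r_jh_j$. Then $\psi$ is a Rademacher sum on $\Omega$, and $\|\varphi\|_2^2\le2\|\psi\|_2^2$. By H\"older's inequality,
\[
\|\psi\|_2^2=\ip{\varphi}{\psi}\le\|\varphi\|_{4/3}\|\psi\|_4
\le3^{1/4}\|\varphi\|_1^{1/2}\|\varphi\|_2^{1/2}\|\psi\|_2.
\]
Hence $\|\varphi\|_2\le2\sqrt3\,\|\varphi\|_1\le K\|\varphi\|_1$.
\end{proof}

\subsection{Pairs and isotropic tensors}

\begin{definition}
A \emph{pair} $(V,W,M)$ consists of a space $V$ built over $E$, a space $W$ built over $\{0\}$, and a bilinear form $M$ on $V\times W$ of norm at most one. An \emph{extension} of it is a pair $(V',W',M')$ in which $V'$ is built over $V$, $W'$ is built over $W$, and $M'$ extends $M$.
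\end{definition}

We keep the letter $M$ for the extended form. The projective norm of a tensor in $V\otimes W$ can only decrease under extension. Given $a\colon H\to V$ and $b\colon H\to W$, define $Q_b\colon V\to H$ and $Q_a'\colon W\to H$ by
\[
\ip{Q_bv}{h}=M(v,bh),\qquad\ip{Q_a'w}{h}=M(ah,w).
\]
Put $\vartheta=\eta/K$.

\begin{lemma}\label{lem:glue}
Let $(V,W,M)$ be a pair. Let $L_2(\Omega)=H\oplus F_+\oplus F_-\oplus F_0$ be an orthogonal decomposition in which $H\oplus F_+$ and $H\oplus F_-$ are $K$-Euclidean. Let $a\colon H\to V$ and $b\colon H\to W$ have norm at most $\vartheta$. Suppose that $G\colon V\to L_\infty(\Omega)$ and $G'\colon W\to L_\infty(\Omega)$ are contractions with
\[
Ga=0,\qquad G'b=0,\qquad(G-Q_b)V\subset F_+,\qquad(G'-Q_a')W\subset F_-.
\]
Then there are an extension $(V',W',M)$ and contractions $a_0\colon F_0\to V'$ and $b_0\colon F_0\to W'$ such that
\[
M(a_0F_0,W')=M(V',b_0F_0)=\{0\},\qquad\pi\big([a,b]+[a_0,b_0]\big)\le1.
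\]
\end{lemma}

\begin{proof}
The map $h+\varphi\mapsto ah$ on $H\oplus F_+$ has norm at most $K\vartheta=\eta$ for the $L_1$-norm. It defines an elementary extension $V'$, with canonical map $y\colon L_1(\Omega)\to V'$. In the same way, $h+\varphi\mapsto bh$ on $H\oplus F_-$ defines $W'$ and $z\colon L_1(\Omega)\to W'$. Set
\[
M(v+y\varphi,\,w+z\psi)=M(v,w)+\ip{Gv}{\psi}+\ip{\varphi}{G'w}.
\]
On the two $\ell_1$-sums, the right side is a form of norm at most one. For $v=-ah$ and $\varphi=h+\varphi_+$ with $\varphi_+\in F_+$, it equals
\[
-M(ah,w)-\ip{Gah}{\psi}+\ip{h+\varphi_+}{G'w}=-M(ah,w)+\ip{h}{Q_a'w}=0.
\]
The relations defining $W'$ are annihilated for the symmetric reason. So $M$ is well defined on $V'\times W'$ and has norm at most one.

Let $a_0$ and $b_0$ be the restrictions of $y$ and $z$ to $F_0\subset L_2(\Omega)$. They are contractions. They pair to zero with everything, because the ranges of $G$ and $G'$ are orthogonal to $F_0$.

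Regard $y$ and $z$ as operators on $L_2(\Omega)$, and let $\mu$ be the probability on $\Omega$. The orthonormal basis $\mu(\omega)^{-1/2}\mathbf 1_{\{\omega\}}$ gives $\pi([y,z])\le\sum_\omega\mu(\omega)=1$. Now compute the same tensor in a basis adapted to the decomposition. Since $y$ vanishes on $F_+$ and $z$ vanishes on $F_-$, we obtain $[y,z]=[a,b]+[a_0,b_0]$.
\end{proof}

\begin{proposition}\label{prop:isotropic}
There is an absolute constant $C_2$ with the following property. Let $(V,W,M)$ be a pair and $H=\ell_2^k$. Let $a\colon H\to V$ and $b\colon H\to W$ be contractions such that $Q_b$ is tame and
\[
M(ah,bh')=0\qquad(h,h'\in H).
\]
Then $\pi([a,b])\le C_2$ in some extension of $(V,W,M)$.
\end{proposition}

\begin{proof}
Put $t=1/\vartheta$. Let $V_1=V\oplus_1L_1(\Delta_H)$ and $W_1=W\oplus_1L_1(\Delta_H)$, and let $M$ be zero whenever one of its arguments lies in a new summand. Define
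\[
a_\pm h=(ah,\pm t\,rh),\qquad b_\pm h=(bh,\pm t\,rh).
\]
The tensor $[a,b]$ is the average of the four tensors $[a_\pm,b_\pm]$, with independent signs. We treat these one after another. Let $[\tilde a,\tilde b]$ be one of them, and let $(V_2,W_2,M)$ be the extension of $(V_1,W_1,M)$ reached so far.

The quotient $V_1/\tilde aH$ is the elementary extension of $V$ given by the map $rh\mapsto\mp ah/t$, whose norm is at most $K/t=\eta$. By \eqref{eq:quotient}, $V_2/\tilde aH$ is built over $E$. Likewise $W_2/\tilde bH$ is built over $\{0\}$.

We have $M(\tilde ah,\tilde bh')=0$ for all $h,h'$. So $Q_{\tilde b}$ and $Q'_{\tilde a}$ induce operators on these two quotients, of norm at most $1+t$. Moreover $Q_{\tilde b}=Q_b$ on $E$. Divide the induced operators by $1+t$ and apply Lemma~\ref{lem:two}. Compose the resulting $G$ and $G'$ with the quotient maps, and multiply them by $\min\{\vartheta,1/C_1\}$. The hypotheses of Lemma~\ref{lem:glue} then hold for $c\tilde a$ and $c\tilde b$, where
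\[
c=\frac{\min\{\vartheta,1/C_1\}}{1+t}
\]
and $F_0$ is the orthogonal complement of $H\oplus F_+\oplus F_-$. In an extension we obtain
\[
\pi\big(c^2[\tilde a,\tilde b]+[a_0,b_0]\big)\le1,
\]
where $a_0$ and $b_0$ are contractions on $F_0$ with $Q_{b_0}=0$ and $Q'_{a_0}=0$.

If $F_0\neq\{0\}$, identify it isometrically with the first of the three subspaces in Theorem~\ref{thm:kashin}. Apply Lemma~\ref{lem:glue} again, to $\vartheta a_0$ and $\vartheta b_0$, with $G=G'=0$ and with the other two subspaces as $F_\pm$. This time there is no fourth summand, so $\pi([a_0,b_0])\le t^2$ in a further extension. Consequently $\pi([\tilde a,\tilde b])\le C_2:=(1+t^2)/c^2$.
\end{proof}

\subsection{Comparison with a reference tensor}

To \emph{add a block of size $s$} to a pair $(V,W,M)$ is to pass to the spaces $V\oplus_1L_1(\{-1,1\}^s)$ and $W\oplus_1\ell_1^s$, with the form
\[
M\big((v,\varphi),(w,\xi)\big)=M(v,w)+\ip{\varphi}{r\xi}.
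\]
This is an extension. Let $x_j$ be the Rademacher functions in the new summand of $V$, and let $w_j$ be the unit vectors in the new summand of $W$. We read the indices modulo $s$. Then $M(x_i,w_j)=\delta_{ij}$. The \emph{reference tensor} of the block is
\[
\bar\beta=\frac1s\sum_{j=1}^sx_j\otimes w_j.
\]

\begin{lemma}\label{lem:compare}
Let $a\colon\ell_2^k\to V$ and $b\colon\ell_2^k\to W$ be contractions such that $Q_b$ is tame and $\sum_{i,j}M(ae_i,be_j)^2\le1$. Put $\tau=\sum_iM(ae_i,be_i)$, and add a block of size $s\ge k$. Then every extension of the enlarged pair has a further extension in which
\[
\pi\big([a,b]-\tau\bar\beta\big)\le4C_2.
\]
\end{lemma}

\begin{proof}
Take a singular value decomposition
\[
M(ah,bh')=\sum_{j=1}^k\sigma_j\ip{h}{p_j}\ip{h'}{q_j},
\]
where $(p_j)$ and $(q_j)$ are orthonormal bases. Then $\sum_j\sigma_j^2\le1$ and $\tau=\sum_j\sigma_j\ip{p_j}{q_j}$. For $\theta\in\{-1,1\}^k$ and $1\le l\le s$, define
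\[
a'h=\sum_{j=1}^k\theta_j\ip{h}{p_j}x_{j+l},\qquad
b'h=\sum_{j=1}^k\theta_j\sigma_j\ip{h}{q_j}w_{j+l}.
\]
Both maps are contractions. They satisfy
\[
M(a'h,b'h')=M(ah,bh'),\qquad M(ah,b'h')=M(a'h,bh')=0,\qquad Q_{b'}|_E=0.
\]
Hence Proposition~\ref{prop:isotropic} applies to both brackets on the right of
\[
[a,b]-[a',b']=2\Big[\frac{a+a'}2,\frac{b-b'}2\Big]+2\Big[\frac{a-a'}2,\frac{b+b'}2\Big].
\]
After finitely many extensions, $\pi([a,b]-[a',b'])\le4C_2$ for all $\theta$ and $l$. Finally,
\[
[a',b']=\sum_{i,j}\theta_i\theta_j\sigma_j\ip{p_i}{q_j}\,x_{i+l}\otimes w_{j+l},
\]
and the average of this tensor over $\theta$ and $l$ is $\tau\bar\beta$.
\end{proof}

\subsection{The inductive limit}

For $V\supset E$, let $\mathcal A_k(V)$ be the set of $(f_1,\dots,f_k)\in(V^*)^k$ such that $\sum_i\|f_i\|^2\le1$ and the operator $v\mapsto(f_i(v))_i$ is tame. Put $c_0=\min\{\vartheta,1/\kappa\}$. The next statement contains Theorem~\ref{thm:construction-intro}.

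\begin{theorem}\label{thm:construction}
There are a separable space $X$, which is the completed union of a chain of elementary extensions starting at $E$, and a tensor $\beta\in X\ptp X^*$ with $\beta(I)=1$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item inequality \eqref{eq:main} holds with $C=12C_2$ for all $T\in\Lop(X)$, all contractions $a\colon\ell_2^k\to X$ and all $(f_i)\in\mathcal A_k(X)$;
\item every $a\colon H\to X$ can be written as $a=yr$, where $y\colon L_1(\Delta_H)\to X$ and $\|y\|\le2\|a\|/c_0$;
\item $X/E$ is infinite-dimensional and has the Schur property.
\end{enumerate}
\end{theorem}

\begin{proof}
We define successive extensions $(V_n,W_n,M)$ of $(V_0,W_0,M)=(E,\{0\},0)$. Once $V_m$ is defined, choose for each $k$ a countable norm-dense set $\mathcal D_{m,k}$ of contractions $\ell_2^k\to V_m$, and a countable weak-star dense set $\mathcal F_{m,k}\subset\mathcal A_k(V_m)$. Both exist because $V_m$ is separable. Call the elements of $\mathcal D_{m,k}\times\mathcal F_{m,k}$ \emph{tasks}. By the usual bookkeeping, we handle one task at each stage, and every task arising from $V_m$ is handled at some stage $n>m$. Put $s_0=1$. At stage $n$, with task $(a,(f_i)_{i\le k})$, we proceed as follows.

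\begin{enumerate}[label=\textup{(\arabic*)}]
\item Extend each $f_i$ to $V_{n-1}$ with the same norm. Add to $W_{n-1}$ a summand $\ell_1^k$ with unit vectors $u_i$. Set $M(v,u_i)=f_i(v)/\|f_i\|$, interpreted as zero if $f_i=0$. Define $be_i=\|f_i\|u_i$. Then $b$ is a contraction, $Q_b=(f_i)_i$ is tame, and
\[
\sum_{i,j}M(ae_i,be_j)^2\le\sum_j\|f_j\|^2\le1.
\]
\item Make the elementary extension of the first space given by $rh\mapsto c_0ah$, and let $y$ be its canonical map. By Lemma~\ref{lem:lift}(i), applied to the second space, $c_0Q_a'$ has a contractive lifting $g$. Set $M(y\varphi,w)=\ip{\varphi}{gw}$. This respects the relation $yr=c_0a$, so we have an extension of the pair.
\item Add a block of size $s_n\ge\max\{k,4s_{n-1}\}$, with reference tensor $\beta_n$. Apply Lemma~\ref{lem:compare} to $(a,b)$. If $n\ge2$, apply it also to the maps $e_j\mapsto x_j$ and $e_j\mapsto s_{n-1}^{-1/2}w_j$ formed from the block of stage $n-1$. These maps satisfy its hypotheses, with bracket $s_{n-1}^{1/2}\beta_{n-1}$ and with $\tau=s_{n-1}^{1/2}$.
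\end{enumerate}
Call the resulting pair $(V_n,W_n,M)$. In it,
\begin{equation}\label{eq:stage}
\pi\big([a,b]-\tau\beta_n\big)\le4C_2,\qquad
\pi(\beta_{n-1}-\beta_n)\le4C_2s_{n-1}^{-1/2}\quad(n\geq2),
\end{equation}
where $\tau=\sum_if_i(ae_i)$. Note that $|\tau|\le\sqrt k\le\sqrt{s_n}$.

Let $X$ be the completion of $\bigcup_nV_n$. The map $w\mapsto M(\cdot,w)$ is a contraction from $\bigcup_nW_n$ to $X^*$. So our tensors define elements of $X\ptp X^*$, and \eqref{eq:stage} remains valid there. The sequence $(\beta_n)$ converges to some $\beta$, with $\beta(I)=1$ and $\pi(\beta-\beta_n)\le8C_2s_n^{-1/2}$. Thus $\pi([a,b]-\tau\beta)\le12C_2$ for every task.

Evaluate this tensor at $T\in\Lop(X)$, and write $S=T-\beta(T)I$. For every task $(a,(f_i))$ arising from $V_m$, we get
\begin{equation}\label{eq:task}
\Big|\sum_i\tilde f_i(Sae_i)\Big|\le12C_2\|T\|,
\end{equation}
where $\tilde f_i=M(\cdot,be_i)\in X^*$ extends $f_i\in V_m^*$ and has norm at most one.

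(i) Let $a\colon\ell_2^k\to X$ be a contraction, let $(f_i)\in\mathcal A_k(X)$, and let $\epsilon>0$. For large $m$ there are $a'\in\mathcal D_{m,k}$ and $v_i\in V_m$ with $\|a-a'\|\le\epsilon$ and $\|Sae_i-v_i\|\le\epsilon$. The restrictions of the $f_i$ to $V_m$ form an element of $\mathcal A_k(V_m)$. Hence some $(f_i')\in\mathcal F_{m,k}$ satisfies $|f_i'(v_i)-f_i(v_i)|\le\epsilon$ for all $i$. For the task $(a',(f_i'))$ we have
\[
|\tilde f_i'(Sa'e_i)-f_i(Sae_i)|\le(\|S\|+3)\epsilon.
\]
Apply \eqref{eq:task} and let $\epsilon\to0$.

(ii) The set $\bigcup_m\mathcal D_{m,k}$ is dense among the contractions $\ell_2^k\to X$. So every contraction can be written as $\sum_{j\ge0}2^{-j}a_j$ with all $a_j$ in this set. By step (2), $c_0a_j=y_jr$ with $\|y_j\|\le1$. Take $y=c_0^{-1}\sum_j2^{-j}y_j$.

(iii) The blocks make $X/E$ infinite-dimensional. It has the Schur property by \eqref{eq:quotient} and Lemma~\ref{lem:schur}.
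\end{proof}

\section{Operators on the limit space}\label{sec:operators}

Let $X$ and $\beta$ be as in Theorem~\ref{thm:construction}, and let $q\colon X\to X/E$ be the quotient map. Fix $T\in\Lop(X)$ and put $S=T-\beta(T)I$.

\begin{lemma}\label{lem:summing}
The operator $qS$ is $2$-summing. If $E=\{0\}$ or $E=L_1[0,1]$, then $S$ is $2$-summing.
\end{lemma}

\begin{proof}
Let $a\colon\ell_2^k\to X$ be a contraction. Any $f_1,\dots,f_k\in E^\perp$ with $\sum_i\|f_i\|^2\le1$ satisfy (T1). Taking the supremum over them in \eqref{eq:main} gives
\[
\Big(\sum_i\|qSae_i\|^2\Big)^{1/2}\le C\|T\|.
\]
This proves the first assertion, and the second for $E=\{0\}$.

Let $E=L_1[0,1]$ and $\sum_i\|f_i\|^2<1$. Simple functions are dense in $L_\infty[0,1]$. By Hahn--Banach, arbitrarily small norm perturbations of the $f_i$ therefore restrict on $E$ to step functions over a common finite measurable partition. The perturbed functionals satisfy (T2), with $E'$ the kernel of the corresponding conditional expectation. So \eqref{eq:main} holds whenever $\sum_i\|f_i\|^2\le1$, and $S$ is $2$-summing.
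\end{proof}

\begin{proposition}\label{prop:Bconvex}
If $E$ is B-convex, then $S$ is strictly singular.
\end{proposition}

\begin{proof}
Suppose that $S$ is an isomorphism on an infinite-dimensional closed subspace $Z$. Put $Y=SZ$, and let $L\colon Y\to Z$ be the inverse of $S|_Z$. By Lemma~\ref{lem:summing}, $q|_Y$ is strictly singular. So $Y$ contains a normalized basic sequence whose distances to $E$ tend to zero as fast as we wish. By the principle of small perturbations, there are an infinite-dimensional closed subspace $E_0\subset E$ and an operator $J\colon E_0\to Y$ with
\[
\|Jx-x\|\le\frac{\|x\|}{2c_E}\qquad(x\in E_0).
\]

Given $k$, take $a\colon\ell_2^k\to E_0$ and $Q\colon E\to\ell_2^k$ from Theorem~\ref{thm:FTJ}. Let $f_i\in X^*$ be a norm-preserving extension of $Q^*e_i/(c_E\sqrt k)$. Then $\sum_i\|f_i\|^2\le1$, and (T1) holds by the Cauchy--Schwarz inequality. Moreover,
\[
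f_i(SLJae_i)=f_i(Jae_i)\ge\frac1{2c_E\sqrt k}.
\]
Since $\|LJa\|\le2\|L\|$, inequality \eqref{eq:main} yields $\sqrt k/(2c_E)\le2C\|L\|\|T\|$. This fails for large $k$.
\end{proof}

\begin{proposition}\label{prop:nuclear}
If $E=\{0\}$, then $X$ has cotype $2$ and $S$ is nuclear.
\end{proposition}

\begin{proof}
Given $x_1,\dots,x_k\in X$, choose a contraction $Q\colon X\to\ell_2^k$ with $\sum_i\ip{Qx_i}{e_i}=(\sum_i\|x_i\|^2)^{1/2}$. Its coordinates can be taken to be multiples of norming functionals of the $x_i$. For the lifting $g$ from Lemma~\ref{lem:lift}(i),
\[
\sum_i\ip{Qx_i}{e_i}=\Ex_\varepsilon\Big[g\Big(\sum_i\varepsilon_ix_i\Big)(\varepsilon)\Big]
\le\kappa\,\Ex_\varepsilon\Big\|\sum_i\varepsilon_ix_i\Big\|.
\]
Thus $X$ has cotype $2$.

Write $\nu$ for the nuclear norm. We claim that there is an absolute constant $C_3$ such that
\begin{equation}\label{eq:nuclear}
\nu(aQ)\le2C_3\|a\|\|Q\|\qquad(Q\colon X\to H,\ a\colon H\to X).
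\end{equation}
Write $a=yr$ as in Theorem~\ref{thm:construction}(ii). Take $g=rQ+N$ from Lemma~\ref{lem:lift}(ii), with $\delta=c_0/4$. Then $aQ=yg-yN$. The inclusion $L_\infty(\Delta_H)\to L_1(\Delta_H)$ has nuclear norm one, so
\[
\nu(yg)\le\|y\|\|g\|\le C_3\|a\|\|Q\|,\qquad C_3=2c_0^{-1}\kappa^{3/2}\delta^{-1/2}.
\]
The operator $yN$ factors through the Euclidean space $L_2(\Delta_H)$, and the product of the norms of the two factors is at most $\|a\|\|Q\|/2$. Repeat the decomposition with this factorization, and continue. The remainders tend to zero in operator norm, and the nuclear norms of the terms removed have sum at most $2C_3\|a\|\|Q\|$. This proves \eqref{eq:nuclear}.

By Lemma~\ref{lem:summing}, $S=AB$ with $B\colon X\to\mathcal H$ and $A\colon\mathcal H\to X$ for some Hilbert space $\mathcal H$. Since $X$ has the Schur property, $A$ is compact. Hence $A=\sum_jA_j$, where the $A_j$ have finite rank and $\sum_j\|A_j\|<\infty$. Applying \eqref{eq:nuclear} with $H=(\ker A_j)^\perp$ gives $\sum_j\nu(A_jB)<\infty$. So $S$ is nuclear.
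\end{proof}

\section{The WCG question and further remarks}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Nonseparable WCG spaces are non-Lotz by \cite[Theorem~1.1(i)]{AABB}. Together with Theorem~\ref{thm:characterization}, this proves (i).

Let the scalars be real. Apply Theorem~\ref{thm:construction} with $E$ a separable B-convex space, or $L_1[0,1]$, or $\{0\}$. By Lemma~\ref{lem:summing} and Proposition~\ref{prop:Bconvex}, $T-\beta(T)I$ is strictly singular for every $T\in\Lop(X)$. So $X$ is Lotz by Theorem~\ref{thm:criterion}. This gives (ii). For $E=\{0\}$, Theorem~\ref{thm:construction}(iii) and Proposition~\ref{prop:nuclear} give (iii).

For complex scalars, take one of these real spaces $X$ and form $X_{\mathbb C}=X\oplus iX$, with norm
\[
\|x+ix'\|=\sup_\theta\|x\cos\theta-x'\sin\theta\|.
\]
Every complex-linear operator on $X_{\mathbb C}$ has the form $T=T_1+iT_2$ with $T_1,T_2\in\Lop(X)$. Put $\chi(T)=\beta(T_1)+i\beta(T_2)$. As a real operator, $T-\chi(T)I$ is a $2\times2$ matrix with strictly singular entries, so it is strictly singular. It is nuclear when $E=\{0\}$. Theorem~\ref{thm:criterion} shows that $X_{\mathbb C}$ is Lotz. The Schur property and cotype $2$ pass from $X$ to $X_{\mathbb C}$, and (iii) follows.

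If $F$ is a complex space and $j\colon F\to X$ is a real-linear isometry, then $x\mapsto jx-i\,j(ix)$ is a complex-linear isometry of $F$ into $X_{\mathbb C}$. A complex B-convex space is B-convex as a real space, and complex $L_1[0,1]$ embeds real-isometrically into real $L_1[0,1]$. This proves (ii).
\end{proof}

\begin{remark}[The excluded subspace]
By Sobczyk's theorem, a separable space containing $c_0$ contains it complementably, so it is non-Lotz. We do not know whether every separable space without a copy of $c_0$ embeds into a separable Lotz space. Argyros and Haydon \cite{AH} asked the corresponding question for indecomposable spaces. The spaces of Theorem~\ref{thm:main}(ii) are indecomposable, so their question has a positive answer for $L_1[0,1]$ and for all separable B-convex spaces.
\end{remark}

\begin{remark}[A converse to the Calkin criterion]
The criterion in \cite[Theorem~1.2]{AABB} says that $X$ is Lotz if it fails the bounded compact approximation property and the noninvertible elements of its Calkin algebra are nilpotent of bounded index. In a separable reflexive space, the compact approximation property implies its metric version \cite{CJ}. By Corollary~\ref{cor:MCAP}, an infinite-dimensional separable reflexive space with such a Calkin algebra is therefore Lotz \emph{if and only if} it fails the compact approximation property. This identifies all infinite-dimensional Lotz subspaces of the reflexive Argyros--Motakis spaces used in \cite{AABB}.
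\end{remark}

\begin{remark}[What is not settled]
Our spaces are not reflexive, since they have infinite-dimensional Schur quotients. Those in Theorem~\ref{thm:main} also fail the compact approximation property: the functional $\beta$ is continuous for uniform convergence on compact sets, it vanishes on compact operators, and $\beta(I)=1$. So the two questions in \cite{AABB} about separable Lotz spaces with the compact or the bounded compact approximation property remain open. By Corollary~\ref{cor:MCAP}, an infinite-dimensional example with the bounded property could not be renormed to have the metric one.
\end{remark}

\end{document}
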